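# Nonperturbative Fujikawa Jacobian and Anomalous Equation of State for 2D Fermi Gases with Classical $SO(2,1)$ Symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We evaluate the Fujikawa Jacobian for dilations of a 2D Fermi gas with attractive contact interactions in the full interacting thermal state, for any number of species and any masses. With a heat-kernel regulator, the Jacobian term equals the Tan contact up to an error that is uniform in the volume and integrable along the renormalization-group flow. From this estimate we prove that the pressure has a finite zero-range limit, that this limit commutes with the thermodynamic limit, and that the anomalous equation of state holds at every positive temperature and for all chemical potentials and binding energies. We also prove that the anomaly is strictly positive and establish its weak-coupling value. A by-product is stability of the second kind for all mass ratios, which settles a problem on the 2D Fermi polaron posed by Griesemer and Linden.

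## I. INTRODUCTION

A contact interaction in two dimensions carries no length scale, and the classical theory has an $SO(2,1)$ symmetry. Quantization breaks it, because renormalization trades the coupling for a two-body binding energy $E_b$ [1,2]. In a gas this anomaly separates the pressure $P$ from the energy density $\mathcal E$. For two fermion species of mass $m$ and bare coupling $g$, one expects

$$
P-\mathcal E=\frac{m}{4\pi}\,g^2\langle\psi^\dagger_\uparrow\psi^\dagger_\downarrow\psi_\downarrow\psi_\uparrow\rangle . \tag{1}
$$

This is the 2D form [5] of Tan's pressure relation [3,4]. Hofmann recognized its right-hand side, the contact term, as the anomaly [6].

Ordóñez [7] approached the problem through Fujikawa's Jacobian and obtained, formally,

$$
P-\mathcal E=\frac{1}{\beta A}\,\mathrm{Tr}\big[\hat\theta\,\delta^3(x-y)\big], \tag{2}
$$

together with an anomalous virial theorem. Here $A$ is the area and $\hat\theta$ generates dilations. That paper left open the general evaluation of the trace, its identification with the contact, and the question of whether spatial and space-time dilations give the same trace. Lin and Ordóñez computed it at one loop in a constant background, for bosons and for fermions [8]. Daza, Drut, Lin and Ordóñez later obtained Eq. (1) from dimensional analysis and the running of $g$, with a treatment of the Jacobian that they describe as heuristic [9].

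These derivations take for granted that the gas has a finite, cutoff-independent pressure once the two-body problem has been renormalized. For an attractive interaction this is a serious assumption, and the rigorous results known to us do not reach it. Dell'Antonio, Figari and Teta constructed the 2D zero-range Hamiltonian, with a lower bound that is exponentially large in the particle number [10]. For one impurity among $N$ fermions, Griesemer and Linden found an $N$-independent bound when the impurity-to-fermion mass ratio exceeds $1.225$, and posed the remaining ratios as an open problem [11]. Moser and Seiringer proved stability and Tan relations for the 3D impurity problem in a range of masses [12].

The strongest result is recent. Using spin-reflection positivity, Goto proved $H\ge -E_b\sqrt{N_1N_2}$ for two species of equal mass in 2D, and established stability and the thermodynamic limit of the ground-state energy in 3D [13]. That method is restricted to equal masses, and the results do not concern positive temperature or the anomaly.

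In this paper we reverse the usual logic. We estimate the Jacobian directly at finite cutoff, Eq. (24), and then use the estimate to construct the zero-range thermodynamics, Eqs. (27) and (28). The size and sign of the anomaly, Eqs. (33) and (34), and stability, Eq. (35), follow. The idea of integrating a cutoff flow goes back to Callan, Symanzik and Polchinski [14]. Here the flow is controlled by the equations of motion and the Pauli principle, with no series expansion and no assumption about the phase of the gas.

## II. THE FUJIKAWA JACOBIAN AND THE ANOMALOUS EQUATION OF STATE

Take $q\ge2$ fermion species $\sigma$ on a square torus of area $A$, with dispersions $\epsilon_\sigma(k)=k^2/2m_\sigma$. We set $\hbar=k_B=1$ and treat the masses as pure numbers, so that $k^2$, $1/A$ and densities are all energies. The index $\alpha=(\sigma,\tau)$, $\sigma<\tau$, runs over any nonempty set of interacting pairs.

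We write $X\lesssim Y$ for $X\le cY$. Positive constants $c$ depend only on $q$ and the masses.

### A. Virial theorem

We regulate the interaction by smearing the fields with the heat kernel (for related uses of such smearing, see [15]):

$$
\psi_{\sigma,t}(x)=\frac1{\sqrt A}\sum_k e^{ik\cdot x-t\epsilon_\sigma(k)}a_{\sigma k},\qquad B_{\alpha,t}(x)=\psi_{\tau,t}(x)\psi_{\sigma,t}(x). \tag{3}
$$

The Hamiltonian with energy cutoff $1/s$ and couplings $g_\alpha\ge0$ is

$$
H=K+V=\sum_{\sigma,k}\epsilon_\sigma(k)a^\dagger_{\sigma k}a_{\sigma k}-\sum_\alpha g_\alpha\int d^2x\,B^\dagger_{\alpha,s}B_{\alpha,s}. \tag{4}
$$

Smeared Fermi fields are bounded, so $V$ is bounded. Hence $Z(A,s,\beta,\mu)=\mathrm{tr}\,e^{-\beta(H-\mu\cdot N)}$ is finite and differentiable in its parameters. We put $T=1/\beta$ and $P_{A,s}=(T/A)\ln Z$.

The two-body density of states is $\rho_\alpha=m_\sigma m_\tau/[2\pi(m_\sigma+m_\tau)]$, and a dimer of binding energy $E_\alpha$ satisfies $1/g_\alpha=\rho_\alpha\int_0^\infty e^{-2sw}dw/(w+E_\alpha)$. Keeping the terms that survive at small $s$, we define the zero-range limit as $s\to0$ with

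$$
\frac1{\rho_\alpha g_\alpha}=\ln\frac{1}{2e^{\gamma}sE_\alpha}, \tag{5}
$$

where $\gamma$ is Euler's constant.

At fixed $g_\alpha$, rescaling all lengths gives

$$
Z(\lambda^2A,\lambda^2s,\lambda^2\beta,\mu)=Z(A,s,\beta,\lambda^2\mu). \tag{6}
$$

The Jacobian is the factor by which the partition function of the dilated system differs from its classically predicted value. Equations (29) and (47) of Ref. [7] express this for spatial and for space-time dilations. In the regulated theory they read

$$
J^\lambda_{\rm space}=\frac{Z(\lambda^2A,s,\beta,\mu)}{Z(A,s,\lambda^{-2}\beta,\lambda^2\mu)},\qquad
J^\lambda=\frac{Z(\lambda^2A,s,\lambda^2\beta,\mu)}{Z(A,s,\beta,\lambda^2\mu)}, \tag{7}
$$

and we adopt them as definitions. By Eq. (6), each numerator is its denominator with $s$ replaced by $\lambda^{-2}s$. For $\lambda=1+\eta$, both Jacobians therefore equal $1+2\eta\beta A\mathcal J+o(\eta)$, where

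$$
\mathcal J=-s\,\partial_sP_{A,s}\big|_g=-2s\sum_\alpha g_\alpha\,\mathrm{Re}\langle B^\dagger_{\alpha,s}\dot B_{\alpha,s}\rangle,\qquad \dot B_{\alpha,t}=\partial_tB_{\alpha,t}. \tag{8}
$$

Thus the two traces of Ref. [7] agree, and $\mathcal J$ is the regulated right-hand side of Eq. (2). Differentiating Eq. (6) gives the anomalous virial theorem, including the term due to the finite volume:

$$
\langle K\rangle+\langle V\rangle=TA\,\partial_A\ln Z-A\mathcal J. \tag{9}
$$

These identities use only scaling. The substantive task is to compare $\mathcal J$ with the contact term,

$$
\mathcal C=\sum_\alpha\rho_\alpha g_\alpha^2D_\alpha,\qquad D_\alpha=\langle B^\dagger_{\alpha,s}B_{\alpha,s}\rangle=\frac{\partial P_{A,s}}{\partial g_\alpha},\qquad D=\sum_\alpha D_\alpha. \tag{10}
$$

### B. Algebraic considerations

Let $e_n$ be the eigenvalues of $H-\mu\cdot N$ and $p_n$ the Gibbs weights. We regard operators as vectors, with

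$$
\|X\|^2=\langle X^\dagger X\rangle=\sum_{m,n}p_n|X_{mn}|^2 . \tag{11}
$$

The operator norm is written $\|X\|_{\rm op}$, and $\|YX\|\le\|Y\|_{\rm op}\|X\|$. The map $\mathcal L=[H-\mu\cdot N,\,\cdot\,]$ multiplies $X_{mn}$ by $\omega=e_m-e_n$. It is self-adjoint and commutes with translations. Its spectral measure $d\nu_X(\omega)$ in the vector $X$ obeys detailed balance,

$$
\int e^{-\beta\omega}d\nu_X(\omega)=\langle XX^\dagger\rangle\le\|X\|^2_{\rm op}. \tag{12}
$$

We have $\{\psi_{\sigma,t}(x),\psi^\dagger_{\sigma,s}(y)\}=G_{\sigma,t+s}(x-y)$, where $G_{\sigma,t}$ is the periodic heat kernel. It is positive, has integral one, and is $\lesssim 1/t+1/A$. Put $G_{\alpha,t}=G_{\sigma,t}G_{\tau,t}$ and $\mu_\alpha=\mu_\sigma+\mu_\tau$. Using $[K,B_{\alpha,t}]=\dot B_{\alpha,t}$ and normal ordering $[V,B_{\alpha,t}]$, we find the exact equation of motion

$$
\mathcal LB_{\alpha,t}=\dot B_{\alpha,t}+\mu_\alpha B_{\alpha,t}+g_\alpha\,G_{\alpha,t+s}*B_{\alpha,s}+R_{\alpha,t}. \tag{13}
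$$

The convolution comes from the double contraction. The single contractions form $R_{\alpha,t}(x)$, which is a finite sum of terms

$$
\pm g_{\alpha'}\int d^2y\;G_{\sigma,t+s}(x-y)\,\psi^\dagger_{\tau',s}(y)\,\psi_{\tau,t}(x)\,B_{\alpha',s}(y). \tag{14}
$$

Here $\alpha=\{\sigma,\tau\}$ and $\alpha'=\{\sigma,\tau'\}$ share the species $\sigma$, and $\tau'=\tau$ is allowed.

We next need two bounds on the momentum distribution. Let $u$ and $\Theta$ be any positive numbers with

$$
\rho_\alpha g_\alpha\le2u,\qquad \max_\sigma(T,\mu_\sigma,1/A)\le\Theta\le1/s. \tag{15}
$$

Put $w_j=2^j\Theta$ and $z_j=sw_j$. Shell $0$ is the set $k^2\le w_0$, and shell $j\ge1$ is $w_{j-1}<k^2\le w_j$. Define $h_j\geq0$ so that $h_j^2$ is $w_j$ times the density of particles in shell $j$. We claim that

$$
\sum_jh_j^2\lesssim uD+\Theta^2,\qquad \sum_jz_jh_j^2\lesssim u^2D+s\Theta^3. \tag{16}
$$

The Pauli principle gives $h_0^2\lesssim\Theta^2$, so only the shells $j\ge1$ need attention.

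For the first bound, let $S$ be the entropy. Since $Z\ge1$, we have $TS-\langle H-\mu\cdot N\rangle\ge0$. The Gibbs variational principle then gives

$$
\tfrac12\langle K\rangle+\langle V\rangle\le TS-\langle\tfrac12K-\mu\cdot N\rangle\le T\ln\mathrm{tr}\,e^{-\beta(K/2-\mu\cdot N)}\lesssim A\Theta^2 .
$$

As $-\langle V\rangle\lesssim AuD$, the first bound follows.

For the second we use the one-particle equation of motion (Lapa [16] bounds occupation numbers by a related commutator method). Suppress the species index and set $\xi_k=\epsilon(k)-\mu$. Then

$$
(\mathcal L+\xi_k)a_k=r_k,\qquad r_k=[V,a_k]. \tag{17}
$$

Up to a factor $e^{-s\epsilon(k)}$, the $r_k$ are the Fourier coefficients of a sum of terms $\pm g_\alpha\psi^\dagger_{\tau,s}(y)B_{\alpha,s}(y)$. Parseval's identity and $\|\psi_{\tau,s}\|^2_{\rm op}\lesssim1/s$ give $A^{-1}\sum_k\|r_k\|^2\lesssim u^2D/s$.

If $\epsilon(k)\ge4\Theta$ and $\omega\ge-\epsilon(k)/4$, then $\omega+\xi_k\ge\epsilon(k)/2$. Applying Eq. (17) at these frequencies and Eq. (12) at the others yields

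$$
\langle a_k^\dagger a_k\rangle\le\frac{4\|r_k\|^2}{\epsilon(k)^2}+e^{-\epsilon(k)/4\Theta}.
$$

Multiply by $s\epsilon(k)^2/A$ and sum over $k$. The modes with $\epsilon(k)<4\Theta$ contribute $\lesssim s\Theta^3$, and the second bound follows.

### C. Evaluation of the Jacobian

Assume now, in addition to Eq. (15), that

$$
u\le u_0,\qquad \rho_\alpha g_\alpha\ge u/2,\qquad s\Theta\le u^4,\qquad s|\mu_\sigma|\le u^4, \tag{18}
$$

where $u_0$ is a small constant depending only on $q$ and the masses. These conditions restrict the cutoff but not the physical coupling: for any fixed $T$, $\mu_\sigma$ and $E_\alpha$ they hold along the trajectory (5) once $s$ is small. Define

$$
l=\ln(1/u),\qquad \Omega=u^3/s,\qquad Q=\mathcal C+u\Theta^2 .
$$

Since $u^2D\lesssim\mathcal C$, Eq. (16) gives $\sum_j(u+z_j)h_j^2\lesssim Q$. Appendix A derives from this the following bounds, valid for all species, all positions and all $t\ge s$:

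$$
\|\nabla B_{\alpha,s}\|^2+\|\psi_{\sigma,s}(x)B_{\alpha,s}(y)\|^2\lesssim \frac{lQ}{s}, \tag{19}
$$

$$
\|\psi_{\sigma,t}(x)B_{\alpha,s}(y)\|^2\lesssim\Big(\frac1t+\Omega\Big)\frac{lQ}{u}. \tag{20}
$$

Insert Eq. (13) at $t=s$ into Eq. (8), and abbreviate $B=B_{\alpha,s}$:

$$
\mathcal J=\sum_\alpha2sg_\alpha\,\mathrm{Re}\Big[g_\alpha\langle B^\dagger\, G_{\alpha,2s}*B\rangle+\langle B^\dagger R_{\alpha,s}\rangle+\mu_\alpha D_\alpha-\langle B^\dagger\mathcal LB\rangle\Big]. \tag{21}
$$

We take the four terms in turn.

i) *The first term is the contact.* By translation invariance,

$$
\mathrm{Re}\langle B^\dagger(0)B(y)\rangle=D_\alpha-\tfrac12\|B(y)-B(0)\|^2,\qquad \|B(y)-B(0)\|\le|y|\,\|\nabla B\|,
$$

where $|y|$ is the distance on the torus. Poisson summation gives $\int G_{\alpha,2s}=(\rho_\alpha/2s)[1+O(s/A)]$, and $s/A\le u^4$. Also $\int|y|^2G_{\alpha,2s}\lesssim1$. By Eq. (19), the first term contributes $\mathcal C+O(u^2lQ)$.

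ii) *The second term is a three-body correlation.* By Eq. (14) and the Cauchy–Schwarz inequality, $|\langle B^\dagger R_{\alpha,s}\rangle|$ is at most $cu$ times a product of two norms of the type $\|\psi_sB_s\|$. By Eq. (19), it contributes $O(u^2lQ)$.

iii) *The third term* contributes $O(u^5D)=O(u^3Q)$.

iv) *The fourth term* is bounded by $csu\int|\omega|\,d\nu_B$ for each $\alpha$. The range $|\omega|\le\Omega$ gives $O(u^4D)=O(u^2Q)$. Since $\beta\Omega\ge1/u$, Eq. (12) bounds the range $\omega<-\Omega$ by a constant times

$$
su\,\Omega e^{-\beta\Omega}s^{-2}=u^{-2}T^2(\beta\Omega)^2e^{-\beta\Omega}\lesssim u^3T^2\le u^2Q.
$$

It remains to show that removing a pair rarely leaves the gas with an excitation energy above $\Omega$. Let $\Pi$ project on $\omega_i<\mathcal L\le2\omega_i$, where $\omega_i=2^i\Omega$ and $i\ge0$. On this subspace $\mathcal L-\mu_\alpha\ge\omega_i/2$. Multiply Eq. (13) by $e^{-(t-s)(\mathcal L-\mu_\alpha)}\Pi$ and integrate over $t\ge s$. The boundary term at infinity vanishes, leaving

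$$
\Pi B=\int_s^\infty dt\;e^{-(t-s)(\mathcal L-\mu_\alpha)}\big[g_\alpha G_{\alpha,t+s}*\Pi B+\Pi R_{\alpha,t}\big]. \tag{22}
$$

Since $\|\Pi B(y)\|$ does not depend on $y$, the first part has norm at most

$$
cu\|\Pi B\|\int_s^\infty e^{-(t-s)\omega_i/2}\,(t^{-1}+\Theta)\,dt\lesssim ul\,\|\Pi B\|.
$$

For small $u_0$ it can be absorbed into the left-hand side. For the second part, Eqs. (14) and (20) give $\|R_{\alpha,t}\|\lesssim(ulQ/s)^{1/2}(t^{-1/2}+\Omega^{1/2})$. Because $\Omega\le\min(\omega_i,1/s)$,

$$
\int_s^\infty e^{-(t-s)\omega_i/2}(t^{-1/2}+\Omega^{1/2})\,dt\lesssim\min\big(\omega_i^{-1/2},\,s^{-1/2}\omega_i^{-1}\big).
$$

Therefore

$$
\omega_i\|\Pi B\|^2\lesssim\frac{ulQ}{s}\min\Big(1,\frac1{s\omega_i}\Big). \tag{23}
$$

The sum over $i$ costs one more factor $l$, so the range $\omega>\Omega$ contributes $O(u^2l^2Q)$.

Collecting i)–iv), we have proved that under conditions (15) and (18)

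$$
\boxed{\;|\mathcal J-\mathcal C|\le c_1\,u^2\ln^2(1/u)\,\big(\mathcal C+u\Theta^2\big)\;} \tag{24}
$$

where $c_1$ depends only on $q$ and the masses.

### D. Derivation of the anomalous equation of state

Let $E_*=\max_\alpha E_\alpha$, and measure the cutoff by $L=\ln[1/(2e^\gamma sE_*)]$. Let $F(L,x)$ denote $P_{A,s}$ with the couplings (5) for the binding energies $e^xE_\alpha$. Then $1/(\rho_\alpha g_\alpha)=L-x+\ln(E_*/E_\alpha)$, and Eqs. (8) and (10) give

$$
\partial_xF=\mathcal C\ge0,\qquad \partial_LF=\mathcal J-\mathcal C. \tag{25}
$$

Take $u=1/L$ and define

$$
\delta(L)=c_1\int_L^\infty\frac{\ln^2v}{v^2}\,dv,\qquad \delta_1(L)=c_1\int_L^\infty\frac{\ln^2v}{v^3}\,dv .
$$

Fix $\Theta$. Call $L\ge4$ *admissible* if $\delta(L)\le1$ and conditions (15) and (18) hold for $|x|\le1$. All large $L$ are admissible, uniformly in $A\ge1/\Theta$. Since $L^4e^{-L}$ decreases, admissibility persists as $L$ grows.

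By Eqs. (24) and (25), $F(L,\delta(L))+\delta_1(L)\Theta^2$ is nonincreasing in $L$, while $F(L,-\delta(L))-\delta_1(L)\Theta^2$ is nondecreasing. The value $F(L,0)$ lies between them. Hence, for admissible $L$ and **every** $L'\ge L$,

$$
F(L,-\delta(L))-\delta_1(L)\Theta^2\;\le\; F(L',0)\;\le\; F(L,\delta(L))+\delta_1(L)\Theta^2 . \tag{26}
$$

At fixed $L$ the right-hand side is bounded uniformly in $A$, because $\|V\|_{\rm op}/A$ is. The pressure thus stays bounded as the cutoff is removed, whatever the binding energies.

The Gibbs principle writes $F$ as a supremum of functions that are affine in $(T,\mu)$ and convex in $x$. So $F$ is jointly convex in $(T,\mu,x)$. As $F\ge0$, we get $\mathcal C(L,x)\le F(L,x+1)$. Applying the preceding bound to the energies $e^2E_\alpha$ shows that $\mathcal C$ is bounded for $|x|\le1$, uniformly in large $L$ and $A$.

The two sides of Eq. (26) therefore differ by $O(\delta(L))$. It follows that $P_{A,0}=\lim_{s\to0}P_{A,s}$ exists and that

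$$
\sup_{A\ge1/\Theta}|P_{A,s}-P_{A,0}|=O\Big(\frac{\ln^2L}{L}\Big), \tag{27}
$$

with a constant that may depend on $\Theta$, $T$, $\mu$ and the $E_\alpha$. Appendix B shows that $\lim_{A\to\infty}P_{A,s}$ exists at fixed $s$. Consequently $P_{A,s}$ converges to a finite pressure $P(T,\mu,E)$ as $s\to0$ and $A\to\infty$, in either order or simultaneously.

By Eqs. (5) and (6), $P(\lambda T,\lambda\mu,\lambda E)=\lambda^2P(T,\mu,E)$. The gradient of $F$ in $(T,\mu,x)$ is $(S/A,\langle N\rangle/A,\mathcal C)$. When finite convex functions converge on an open set, their gradients at a point stay bounded, and every limit point is a subgradient of the limit function [17]. Such a limit point $(\mathsf s,n,\mathcal C)$ satisfies

$$
\lambda^2P\ge P+(\lambda-1)(T\mathsf s+\mu\cdot n)+\mathcal C\ln\lambda
$$

for $\lambda$ on both sides of $1$. This forces $2P=T\mathsf s+\mu\cdot n+\mathcal C$. The energy density $\langle H\rangle/A$ tends to $\mathcal E=T\mathsf s+\mu\cdot n-P$, and $\mathcal J-\mathcal C\to0$ by Eq. (24). We arrive at

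$$
\boxed{\;P-\mathcal E=\lim\mathcal J=\lim\sum_\alpha\rho_\alpha g_\alpha^2\langle B^\dagger_{\alpha,s}B_{\alpha,s}\rangle\;} \tag{28}
$$

for all $T>0$, all real $\mu_\sigma$ and all $E_\alpha>0$.

The limits are finite. They are unique wherever $P$ is differentiable, which by convexity is almost everywhere. At a first-order transition, every sequence $s\to0$, $A\to\infty$ has a subsequence along which the gradient converges, and Eq. (28) holds along each such subsequence.

### E. Size and sign of the anomaly

Now take $\Theta=\max_\sigma(T,|\mu_\sigma|)$, and let $\Lambda=\ln(\Theta/E_*)\to\infty$ at fixed ratios $E_\alpha/E_*$. In this subsection $u=1/\Lambda$ and $l=\ln\Lambda$, and all estimates are uniform in $T$ and $\mu$. Let $P_0$ be the ideal-gas pressure and $n^0_\sigma=(m_\sigma T/2\pi)\ln(1+e^{\beta\mu_\sigma})$ the ideal-gas densities.

The cutoff $s_1=u^5/\Theta$ is admissible for large $\Lambda$. By Eq. (26), $P$ lies, up to $o(u\Theta^2)$, between two pressures at cutoff $s_1$ whose couplings satisfy $\rho_\alpha g_\alpha=u[1+o(1)]$. We evaluate these pressures in two steps.

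First we lower the cutoff at fixed $g$. For $s_1\le s\le1/\Theta$, Eqs. (A2) and (16) give $D\lesssim l(uD+\Theta^2)$, and hence $D\lesssim l\Theta^2$. They also give $s^2\|\dot B\|^2\lesssim u^2D+s\Theta^3$. By Eq. (8),

$$
|s\,\partial_sP_{A,s}|\lesssim\Theta^2\big(u^2l+u\sqrt{l\,s\Theta}\big). \tag{29}
$$

Moving from $s_1$ to $s_2=u^{1/8}/\Theta$ therefore changes the pressure by $o(u\Theta^2)$.

Second, we compute $D_\alpha$ at $s=s_2$. Introduce the scalar product $(X,Y)_+=\langle\{X^\dagger,Y\}\rangle$ and the function $f(\omega)=(1+e^{-\beta\omega})^{-1}$. In the energy eigenbasis one checks that $\langle X^\dagger Y\rangle=(X,f(\mathcal L)Y)_+$. Moreover,

$$
|f(\omega)-f(-\xi)|\le2|\omega+\xi|/|\xi| .
$$

This is trivial if $|\omega+\xi|\ge|\xi|/2$. Otherwise it follows from $f'\le\beta e^{-\beta|\xi|/2}\le2/|\xi|$ between $\omega$ and $-\xi$.

Put $d_k=[f(\mathcal L)-f(-\xi_k)]a_k$. Equation (17) gives $\|d_k\|_+\le\min(1,2\|r_k\|_+/|\xi_k|)$. Parseval's identity, now with operator norms, gives $A^{-1}\sum_k\|r_k\|_+^2\lesssim u^2s^{-3}$. Splitting the sum at $|\xi_k|=u^{2/3}/s$, we find

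$$
\limsup_{A\to\infty}\frac1A\sum_k\|d_k\|_+^2\lesssim \frac{u^{2/3}}{s}. \tag{30}
$$

The $d_k$ are orthogonal, since they carry different momenta. Let $\tilde\psi_{\sigma,s}$ be $\psi_{\sigma,s}$ with each mode multiplied by the Fermi factor $f(-\xi_k)$. Then, as $A\to\infty$,

$$
\langle X^\dagger\psi_{\sigma,s}\rangle=\langle\{X^\dagger,\tilde\psi_{\sigma,s}\}\rangle+O\big(\|X\|_{\rm op}u^{1/3}s^{-1/2}\big).
$$

Use this with $X=\psi^\dagger_{\tau,s}\psi_{\tau,s}\psi_{\sigma,s}$, and then for species $\tau$ with $X=\psi_{\tau,s}$. The result is

$$
D_\alpha=n^0_\sigma n^0_\tau+O\big(s_2\Theta^3+u^{1/3}s_2^{-2}\big)=n^0_\sigma n^0_\tau+O(u^{1/12}\Theta^2). \tag{31}
$$

This holds uniformly for $0\le\rho_\alpha g_\alpha\le2u$. Integrating Eq. (10) from $g=0$ gives

$$
P=P_0+\frac1\Lambda\sum_\alpha\frac{n^0_\sigma n^0_\tau}{\rho_\alpha}+o\Big(\frac{\Theta^2}{\Lambda}\Big). \tag{32}
$$

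At fixed $T$ and $\mu$, the pressure is convex in $\Lambda$, and $\mathcal E-P$ is a subgradient by Eq. (28). Bound this subgradient by the difference quotients between $\Lambda$ and $(1\pm\varepsilon)\Lambda$. Letting $\Lambda\to\infty$ and then $\varepsilon\to0$, we obtain

$$
\boxed{\;P-\mathcal E=\frac{2\pi}{\ln^2(\Theta/E_*)}\Big[\sum_{\alpha}\Big(\frac1{m_\sigma}+\frac1{m_\tau}\Big)n^0_\sigma n^0_\tau+o(\Theta^2)\Big].\;} \tag{33}
$$

For $T>0$ the sum is positive. By convexity, $P-\mathcal E$ cannot decrease when all binding energies are increased by a common factor. Hence

$$
P>\mathcal E\qquad\text{for all }T>0,\ \mu_\sigma\in\mathbb R,\ E_\alpha>0. \tag{34}
$$

### F. Stability for arbitrary masses

Raising every $E_\alpha$ to $E_*$ only lowers $H$, so assume $E_\alpha=E_*$. Fix a large $L_1$, depending only on $q$ and the masses, and let $s_*$ be the corresponding cutoff. Set

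$$
\mu_1=0,\qquad \mu_\sigma=-\Delta\quad(\sigma\ne1),\qquad \Delta=\frac{1}{s_*L_1^4}\equiv c_0E_* .
$$

Then $L_1$ is admissible whenever $\Theta=\max(T,1/A)\le\Delta$. Write $N'=\sum_{\sigma\ne1}N_\sigma$.

At cutoff $s_*$, apply Eq. (A1) to $B_\alpha$, with the shells built on $\Delta$ instead of $\Theta$. When both factors lie in shell $0$, place one with $\sigma\ne1$ on the right. This gives $AD\lesssim\Delta\langle N'\rangle+\langle K\rangle\ln L_1$.

The couplings are $O(1/L_1)$, so for large $L_1$ we have $-\langle V\rangle\le\Delta\langle N'\rangle+\frac12\langle K\rangle$. Thus

$$
A\,F(L_1,\delta(L_1))\le TS-\tfrac12\langle K\rangle\le T\ln\mathrm{tr}\,e^{-\beta K/2},
$$

which vanishes as $T\to0$. In the same limit $-AF(L',0)$ tends to the lowest eigenvalue of $H+\Delta N'$. Equation (26) then yields, for all $s\le s_*$ and $A\ge1/\Delta$,

$$
\boxed{\;H\ge-c_0E_*\sum_{\sigma\ne1}N_\sigma-\frac cA .\;} \tag{35}
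$$

Any species can be labeled $1$. For two species the bound is $-c_0E_b\min(N_1,N_2)-c/A$.

To connect this with Ref. [11], take $N$ fermions of mass $1/2$ and one impurity of mass $M/2$, at total momentum zero. The zero-range Hamiltonian $H_N$ of that paper satisfies $H_N\ge E$, for $E<0$, whenever the following operator on $N-1$ fermions is nonnegative:

$$
\phi(E)=\frac{\pi M}{M+1}\ln\frac{\frac{P_f^2}{M+1}+H_f-E}{E_b}+\int d^2p\,d^2k\;a_p^\dagger\,\frac{1}{\frac{(P_f+p+k)^2}{M}+H_f+p^2+k^2-E}\,a_k . \tag{36}
$$

Here $P_f$ and $H_f$ are the momentum and kinetic energy of the fermions. The second term is bounded at fixed $N$ [11].

In this sector our Hamiltonian is $K-gW^\dagger W$, with $W=A^{-1/2}\sum_ke^{-s[k^2+(P_f+k)^2/M]}a_k$. For $E<-c_0E_b$ and large $A$, Eq. (35) gives $K-E\ge gW^\dagger W$. This is equivalent to

$$
g^{-1}-W(K-E)^{-1}W^\dagger\ge0 .
$$

Normal order this operator and test it on a continuous, compactly supported function of the momenta. As $A\to\infty$, the sums become integrals. As $s\to0$, the contraction combines with Eq. (5) to give $(2\pi)^{-2}$ times the first term of Eq. (36). The exchange term tends to $(2\pi)^{-2}$ times the second, by dominated convergence.

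Such test functions form a core for $\phi(E)$, which is a multiplication operator plus a bounded one. Hence $\phi(E)\ge0$, and

$$
H_N\ge-c_0(M)\,E_b\qquad\text{for every }N\text{ and every }M>0 . \tag{37}
$$

This answers the question of Ref. [11]. Equations (24), (28), (33) and (35) are our principal results.

## III. COMMENTS AND CONCLUSIONS

We have evaluated the Jacobian in Eq. (2) in the interacting thermal state and used the result to prove that the zero-range gas has a pressure obeying the anomalous equation of state. We close with some remarks on scope.

- The form of Eq. (28) is the one expected from Refs. [3–9], and the leading term of Eq. (32) is familiar from perturbation theory [18]. What is new is the bound (24) and what it proves: the existence of the limits, the validity of these formulas with controlled errors, the strict inequality (34), and stability without a restriction on masses or species.

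- The power of $u$ in Eq. (24) is essential. A relative error of order $u=1/L$ would still identify $\mathcal J$ with $\mathcal C$ to leading order. It would not be integrable in $L$, so it would not show that the pressure is finite.

- The constant $c_0$ is not sharp. For two species with equal masses and comparable populations, Goto's bound [13] is better. Equation (35) improves on it at large population imbalance, and it also covers unequal masses and more than two species.

- Reference [7] works explicitly with bosons and states its results for fermions as well. Our proof needs Fermi statistics. For attractive bosons $Z$ diverges, since $N$ particles in one mode have an energy of order $-N^2$. For repulsive interactions, the two-body relation (5) does not allow $s\to0$ at a fixed scattering scale.

- We have defined the zero-range pressure through one regulator and treated only the homogeneous gas. We have not proved independence of the regulator or treated harmonic traps.

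## APPENDIX A: Pauli estimates leading to Eqs. (19) and (20)

For a square-summable multiplier $b$, let $\psi_\sigma[b](x)=A^{-1/2}\sum_kb(k)e^{ik\cdot x}a_{\sigma k}$. The anticommutation relations and translation invariance give

$$
\|\psi_\sigma[b]\|_{\rm op}^2=\frac1A\sum_k|b(k)|^2,\qquad \|\psi_\sigma[b]\|^2=\frac1A\sum_k|b(k)|^2\langle a^\dagger_{\sigma k}a_{\sigma k}\rangle .
$$

Consider a product of such fields, of any species and at any positions, and decompose each factor into shells. Group the terms by the highest shell $j$ that occurs and by the first factor $i$ that lies in it. Anticommute that factor to the right, and bound the others in operator norm. This gives

$$
\Big\|\prod_i\psi[b_i]\Big\|\le\sum_j\sum_i\frac{h_j}{\sqrt{w_j}}\;\sup_{\text{shell }j}|b_i|\;\prod_{i'\ne i}\Big(\frac1A\sum_{k^2\le w_j}|b_{i'}(k)|^2\Big)^{1/2}. \tag{A1}
$$

Since $\Theta\ge1/A$, we have $A^{-1}\sum_{k^2\le w_j}e^{-2t\epsilon_\sigma(k)}\lesssim\min(w_j,t^{-1}+\Theta)$. In a shell $j\ge1$ we have $e^{-t\epsilon_\sigma(k)}\le e^{-ctw_j}$, while in shell $0$ we use $z_0\le1$. A gradient costs a factor $\sqrt{w_j}$, and a $t$-derivative costs a factor $cw_j$. Thus

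$$
\|B_{\alpha,s}\|\lesssim\sum_je^{-cz_j}h_j,\qquad 
\sqrt s\,\|\nabla B_{\alpha,s}\|\lesssim\sum_je^{-cz_j}\sqrt{z_j}\,h_j,\qquad 
s\|\dot B_{\alpha,s}\|\lesssim\sum_je^{-cz_j}z_jh_j, \tag{A2}
$$

and, for $t\ge s$,

$$
\|\psi_{\sigma,t}(x)B_{\alpha,s}(y)\|\lesssim\sum_je^{-cz_j}\min(w_j,t^{-1}+\Theta)^{1/2}\,h_j . \tag{A3}
$$

For the terms of Eq. (A3) in which $\psi_{\sigma,t}$ carries the highest shell, we used $\sqrt w\,e^{-ctw}\lesssim\min(w,1/t)^{1/2}e^{-csw/2}$.

The $z_j$ form a geometric sequence. Therefore, with $v=t^{-1}+\Omega\ge u^3/s$,

$$
\sum_j\frac{z_je^{-2cz_j}}{u+z_j}\lesssim l,\qquad \sum_je^{-2cz_j}\min(w_j,v)\lesssim vl . \tag{A4}
$$

Equation (19) follows from the first sum, the Cauchy–Schwarz inequality and $\sum_j(u+z_j)h_j^2\lesssim Q$. Equation (20) follows in the same way from the second sum, $\Theta\le\Omega$ and $\sum_jh_j^2\lesssim Q/u$.

## APPENDIX B: The large-volume limit at fixed cutoff

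We adapt a standard localization argument (cf. [19]). Fix $s$, $g$, $T$ and $\mu$; constants in this appendix may depend on them. Since $\|V\|_{\rm op}=O(A)$, the pressure is bounded for large $A$. By convexity in $\mu$, so is the density.

Consider a torus of side $d$ and put $b=\sqrt d$. Choose a smooth real $\chi$ that is supported in $[-b,d+b]^2$, equals $1$ on $[b,d-b]^2$, and satisfies $|\nabla\chi|\le c/b$ and $\sum_{n\in\mathbb Z^2}\chi(x+nd)^2=1$. The map $\varphi\mapsto\chi\varphi$ is an isometry from periodic functions to functions supported in the larger square. It raises the kinetic energy by at most $c\,b^{-2}\|\varphi\|_{L^2}^2$, because the cross terms cancel in the sum over translates.

Apply this isometry to the Gibbs state, and place $\lfloor d'/(d+2b)\rfloor^2$ disjoint copies of the result in a torus of side $d'$. Entropies and particle numbers add, and the kinetic energy rises by $O(b^{-2})$ per particle.

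The interaction density is nonpositive, so for an upper bound on the energy we may keep it only in the cores $[2b,d-2b]^2$. There its expectation differs by $o(1)$, as $d\to\infty$, from that on the small torus. Indeed, the pulled-back smearing functions differ from those of the small torus by $o(1)$ in $L^2$, and the $L^2$ norm is the operator norm of a smeared field.

The Gibbs variational principle now gives $\liminf_{A'\to\infty}P_{A',s}\ge P_{d^2,s}-o(1)$. Taking the upper limit as $d\to\infty$ shows that $\lim_{A\to\infty}P_{A,s}$ exists.
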